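\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\x}{\mathbf x}
\newcommand{\sN}{\mathsf N}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\e}{\mathrm e}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Poisson statistics for the hydrogen Zeeman Hamiltonian]{Poisson statistics of eigenvalues for the hydrogen atom Zeeman Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two theorems of Berry--Tabor type for the hydrogen atom in a constant magnetic field $B$. First, fix the azimuthal quantum number and the parity, and consider the levels with principal quantum number of order $n$. If $B^2n^7\to\infty$ more slowly than any power of $n$, the unfolded levels converge to a Poisson process and their spacings have the limiting density $e^{-s}$. If $B^2n^7$ has a finite positive limit, we obtain an explicit law that is not Poisson. Second, for every fixed $B>0$, the discrete spectrum has Poissonian pair correlation. The operator is not random, there is no average over the field, and no Diophantine condition is imposed. The proofs locate the eigenvalues with an error smaller than their mean spacing and then exploit sign properties of the classical periods.
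\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: Local eigenvalue statistics.}

A small perturbation of an operator with periodic classical flow splits each degenerate eigenvalue into a cluster. A.~Weinstein \cite{We} found the limiting density of these clusters on manifolds with closed geodesics, and A.~Uribe and C.~Villegas-Blas \cite{UV} did so for bounded perturbations of the hydrogen atom. M.~Avenda\~no-Camacho, P.~D.~Hislop and C.~Villegas-Blas \cite{AHV}, building on \cite{AHS}, treated the \textbf{Zeeman Hamiltonian}
\begin{equation}
H(B)=-\frac12\Delta-\frac1{|\x|}+\frac{B^2}8\rho^2-\frac B2L_3\qquad\text{on }L^2(\R^3).
\end{equation}
Here the field points along the $z$-axis, $\rho$ is the distance to this axis, and $L_3$ is the angular momentum about it. They found the limiting density of the $n$-th cluster when the scaled field $Bn^3$ is of order $n^{-q}$ with $q>33/2$. Such fields keep the clusters far apart.

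Much of the physical interest in $H(B)$ concerns stronger fields, where the clusters overlap, and a finer scale, that of the spacing between neighboring levels. The classical motion is not integrable \cite{KS}. It passes from regular to chaotic as the scaled field grows, and the computed spacing statistics pass from the Poisson law to the random matrix law \cite{WF,DG2}. This has made $H(B)$ a standard example in quantum chaos \cite{FW}. Poisson statistics on the regular side are what the conjecture of M.~Berry and M.~Tabor \cite{BT} predicts.

The main rigorous results on that conjecture concern the pair correlation of spectra given by explicit quadratic polynomials. P.~Sarnak \cite{Sa} treated almost every flat two-torus, A.~Eskin, G.~Margulis and S.~Mozes \cite{EMM} Diophantine two-tori, and J.~Marklof \cite{Mar} tori with Diophantine flux. Recently W.~Kim, J.~Marklof and M.~Welsh \cite{KMW} treated Diophantine three-dimensional boxes, and C.~Lutsko \cite{Lu} the three-particle Sutherland model. Finitely many higher correlations are known for almost every torus of large dimension \cite{Va}, and the full Poisson law is known for lattice point models with rough random boundaries \cite{Si,Maj}. As noted in \cite{KMW}, there has been no example with a complete proof.

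In this paper we prove Poisson statistics for $H(B)$ itself, in two regimes. Let $\cH_m$ be the subspace on which $L_3=m$.

The first regime is that of weak fields, with all symmetries removed. Fix $m\in\Z$ and a parity under $z\mapsto-z$. Write the eigenvalues below $-Bm/2$ in this sector, with multiplicity, as
\[
-\frac{Bm}2-\frac1{2\nu_i^2},\qquad 0<\nu_1\le\nu_2\le\cdots,
\]
and define the \textbf{unfolded levels} $\lambda_i=\nu_i^2/4$. Let $n\to\infty$, let $B=B(n)$, and put
\begin{equation}
M=\frac{B^2n^7}{16}.
\end{equation}
About $5M$ clusters overlap near $\nu=n$. Given a length $\ell$, choose $\lambda$ uniformly in $\Lambda=[n^2/4,(n+\ell)^2/4]$, and let $\Xi_n=\sum_i\delta_{\lambda_i-\lambda}$ be the spectrum seen from $\lambda$.

\begin{theorem}\label{thm1}
Suppose that $M\to\infty$, that $\log M/\log n\to0$, and that $M\le\ell\le n$. Then $\Xi_n$ converges in distribution to the Poisson process of intensity one. Moreover, for every $s>0$,
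\begin{equation}\label{gaps}
\lim_{n\to\infty}\frac{\#\{i:\lambda_i\in\Lambda,\ \lambda_{i+1}-\lambda_i>s\}}{\#\{i:\lambda_i\in\Lambda\}}=e^{-s}.
\end{equation}
\end{theorem}

In the semiclassical notation of \cite{AHV}, where $h=1/n$, the theorem applies for instance to $\epsilon(h)=h^{1/2}\log(1/h)$. To our knowledge it is the first proof of the Poisson spacing law for an explicit, non-random family of Schr\"odinger operators.

The second regime concerns a single operator. For fixed $B>0$, the essential spectrum of $H(B)$ on $L^2(\R^3)$ is $[B/2,\infty)$, and there are infinitely many eigenvalues $E_1\le E_2\le\cdots$ below it \cite{AHS}. We unfold them by setting $\mu_i=B(B-2E_i)^{-5/2}$.

\begin{theorem}\label{thm2}
For every $B>0$ we have $\mu_i\sim i$, and for all $a<b$,
\begin{equation}
\lim_{X\to\infty}\frac1X\,\#\{(i,j):i\ne j,\ \mu_i\le X,\ a\le\mu_j-\mu_i\le b\}=b-a.
\end{equation}
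\end{theorem}

Counting asymptotics of the type $\mu_i\sim i$ are known, see \cite{Ta}. The new assertion is the pair correlation.

The third theorem describes what happens at the two ends of the range in Theorem \ref{thm1}. Let $\kappa$ be the probability density that vanishes outside $(0,5)$ and is given there by
\begin{equation}\label{kappa}
\kappa(w)=\frac1{2\pi}\int_{\max(1,w)}^5\frac{dc}{\sqrt{c(c-1)(c-w)(5-c)}}.
\end{equation}

\begin{theorem}\label{thm3}
Let $s>0$.
\begin{enumerate}
\item If $M\to M_0\in(0,\infty)$, $n$ is an integer and $\ell=1$, then
\begin{equation}\label{cross}
\lim_{n\to\infty}\PP\big(\Xi_n([0,s])=0\big)=\int_0^1\prod_{j\in\Z}\Big(1-\frac s{M_0}\,\kappa\Big(\frac{y-j}{M_0}\Big)\Big)_+dy .
\end{equation}
The right side is constant for large $s$, so the statistics are not Poisson.
\item If $M\to\infty$, $M\le\ell\le n$, and $M^{r^2-1}=o(n)$ for an integer $r\ge2$, then
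\[
\limsup_{n\to\infty}\big|\PP\big(\Xi_n([0,s])=0\big)-e^{-s}\big|\le s^r/r!.
\]
\end{enumerate}
\end{theorem}

Thus the hypothesis $M\to\infty$ in Theorem \ref{thm1} cannot be dropped. The upper restriction on $M$ comes from the method. We do not obtain the exact Poisson law when $M$ is a power of $n$, nor higher correlations at fixed $B$. In both of our regimes the motion becomes integrable only in the limit, with one frequency much smaller than the other. The Berry--Tabor conjecture for a fixed nondegenerate integrable system is not addressed here.

The idea that many superposed sparse sequences of levels should look Poissonian is an old one, see \cite{BR}. The task is to identify these sequences accurately enough and to prove that they are independent. For the first step we use the oscillator representation of the Coulomb problem \cite{DG1} and the approximate invariant of E.~Solov'ev \cite{So} and D.~Herrick \cite{He}. At fixed field we use the adiabatic approximation \cite{SS,AHS}, J.~Dunham's contour form of the quantization rule \cite{Du}, and the Green transform \cite{Hi}. For the second step we adapt the combination of Poisson summation, Wronskian bounds and van der Corput's lemma that C.~Lutsko, A.~Sourmelidis and N.~Technau \cite{LST,LT1,LT2} developed for the sequences $\alpha k^\theta$ and $\alpha(\log k)^A$ modulo one. Those papers are the closest to ours in method.

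\subsection{Contents.}
In section \ref{s2} we convert the weak field problem to one about band matrices, whose eigenvalues we locate in section \ref{s3}. Section \ref{s4} contains a limit theorem that serves in both regimes. Theorems \ref{thm1} and \ref{thm3} are proved in section \ref{s5}. In section \ref{s6} we derive a uniform quantization rule at fixed field, and in section \ref{s7} we prove Theorem \ref{thm2}. Two appendices establish the required properties of the classical actions.

We write $\e(y)=e^{2\pi iy}$. The number of eigenvalues of $A$ below $\lambda$ is $\cN(A,\lambda)$. The positive constants $c,C$ may change from one occurrence to the next.

\section{The basic operators and scaling.}\label{s2}

In this section and the next, eigenvalues are counted in the fixed symmetry sector. The number of $\nu_i<\nu$ is the Morse index of the quadratic form of $H(B)+Bm/2+1/(2\nu^2)$. After the dilation $\x\to\nu\x$, this form is a positive multiple of
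\[
\int\Big(\tfrac12|\nabla\psi|^2+\tfrac12|\psi|^2+g\rho^2|\psi|^2\Big)d\x-\nu\int|\psi|^2\frac{d\x}{|\x|},\qquad g=g(\nu)=\frac{B^2\nu^4}8 .
\]
On $L^2(d\x/|\x|)$ the first integral is the closed form of $\sN+gW$, where $\sN=\frac12|\x|(1-\Delta)$ and $W=|\x|\rho^2\ge0$. Hence
\begin{equation}\label{count}
\#\{i:\nu_i<\nu\}=\cN(\sN+g(\nu)W,\nu).
\end{equation}

In the parabolic coordinates $\xi_{1,2}=|\x|\pm z$, the space with $L_3=m$ becomes $L^2(\R_+^2,d\xi_1d\xi_2)$, and the reflection exchanges $\xi_1$ and $\xi_2$. We have
\[
\sN=\sN_1+\sN_2,\qquad \sN_i=-\partial_{\xi_i}\xi_i\partial_{\xi_i}+\frac{m^2}{4\xi_i}+\frac{\xi_i}4,\qquad W=\tfrac12(\xi_1+\xi_2)\xi_1\xi_2 .
\]
The normalized Laguerre functions $\phi_a\propto(-1)^a\xi^{|m|/2}e^{-\xi/2}L_a^{|m|}(\xi)$, $a\ge0$, form an eigenbasis of $\sN_i$, with eigenvalues $a+(|m|+1)/2$. Their recurrence relation reads
\[
\xi_i=2\sN_i+K_i^++K_i^-,\qquad K^+\phi_a=\sqrt{(a+1)(a+1+|m|)}\,\phi_{a+1},\qquad K^-=(K^+)^*.
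\]
These operators satisfy $[\sN_i,K_i^\pm]=\pm K_i^\pm$ and $[K_i^-,K_i^+]=2\sN_i$. The eigenspace of $\sN$ with eigenvalue $j$ is the \textbf{$j$-th shell}. It is spanned by the $\phi_a\otimes\phi_b$ with $a+b=j-|m|-1$, and its part of either parity has dimension $j/2+O(1)$.

Let $\cP^d$ be the space of polynomials of degree at most $d$ in the $\sN_i$ and $K_i^\pm$. Then $[\cP^d,\cP^{d'}]\subset\cP^{d+d'-1}$. Each $P\in\cP^d$ has norm $O(j^d)$ on the shells up to $j$, and it splits as $P=\sum_{|l|\le d}P_l$ with $[\sN,P_l]=lP_l$. Since $(\xi_i^2)_0=6\sN_i^2-(m^2-1)/2$ and $(\xi_i^2)_{\pm1}=K_i^\pm(4\sN_i\pm2)$, the part of $W\in\cP^3$ that preserves the shells is
\begin{equation}\label{W0}
W_0=2\sN\Big(3\sN_1\sN_2-\frac{m^2-1}4+K_1^+K_2^-+K_1^-K_2^+\Big).
\end{equation}

\section{Spectral analysis of overlapping eigenvalue clusters.}\label{s3}

Throughout this section we assume that
\begin{equation}\label{standing}
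M\ge c,\qquad M^3=o(n),\qquad |\nu-n|\le n/2 .
\end{equation}
Then $g=O(M/n^3)$. The quantity $\eta=M^3/n^2$ is $o(1/n)$, so it is negligible compared with the mean spacing $2/n$ of the $\nu_i$.

\subsection{Separation of the shells.}
We use the following form of IMS localization. We write $A|_\Pi$ for the compression of $A$ to the range of a projector $\Pi$.

\begin{lemma}\label{ims}
Let $A$ be self-adjoint and bounded below, with discrete spectrum, and let $\Pi$ be an orthogonal projector of finite rank with range in its domain. Let $\chi_1,\chi_2$ be self-adjoint, with $\chi_1^2+\chi_2^2=1$ and with the ranges of $\chi_1$ and $1-\chi_2$ in that of $\Pi$. If $\|[\chi_i,[\chi_i,A]]\|\le\beta$ and $\chi_2A\chi_2\ge(\lambda+\beta)\chi_2^2$, then
\[
\cN(A|_\Pi,\lambda)\le\cN(A,\lambda)\le\cN(A|_\Pi,\lambda+\beta).
\]
\end{lemma}

\begin{proof}
The first inequality is the min-max principle. Since $A=\sum\chi_iA\chi_i+\frac12\sum[\chi_i,[\chi_i,A]]$, we have $A-\lambda\ge\chi_1(A-\lambda-\beta)\chi_1$, which gives the second.
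\end{proof}

Define
\[
S_1=\sum_{l\ne0}W_l/l,\qquad \widetilde W=[S_1,W]+\tfrac12[S_1,[S_1,\sN]],\qquad S_2=\sum_{l\ne0}\widetilde W_l/l .
\]
Then $S_1\in\cP^3$ and $S_2\in\cP^5$ are antisymmetric, $\widetilde W\in\cP^5$ is symmetric, and all three commute with the reflection. Let $A^\sharp(g)$ be the restriction of $\sN+gW_0+g^2\widetilde W_0$ to the shells $j\le3n$.

\begin{proposition}\label{normal}
With $g=g(\nu)$,
\[
\cN(A^\sharp(g),\nu-C\eta)\le\#\{i:\nu_i<\nu\}\le\cN(A^\sharp(g),\nu+C\eta).
\]
\end{proposition}

\begin{proof}
1. Let $\cS$ be the class of sums of boundedly many terms $n^{-d}f(\sN/n)P$, where $P$ is a monomial of bounded degree $d$ and $f$ stays in a bounded subset of $C_c^\infty(\R)$. Its elements have norm $O(1)$. Moving a monomial past $f(\sN/n)$ shifts the argument of $f$ by $O(1/n)$, and commutators of monomials lose one degree. Therefore $[\cS,\cS]$ and $[\cS,n^{-d}P]$, for fixed $P\in\cP^d$, lie in $n^{-1}\cS$.

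\noindent 2. Take a real $\vartheta\in C_c^\infty(\R)$ equal to one on $[0,4]$. Put
\[
A=\sN+gW,\qquad S=\vartheta(\sN/n)(gS_1+g^2S_2)\vartheta(\sN/n)\in M\cS .
\]
The operator $S$ involves finitely many shells, so $e^S$ is unitary and preserves the domain of $A$. By step 1, $\operatorname{ad}_S^iA\in M^in^{1-i}\cS$ for $i=1,2,3$. Taylor's formula gives
\[
e^SAe^{-S}=A'+O(\eta),\qquad A'=A+[S,A]+\tfrac12[S,[S,A]],
\]
with the error in operator norm.

\noindent 3. Let $\Pi$ project onto the shells $j\le3n$. The cutoff $\vartheta$ does not affect $A'|_\Pi$, which is thus the compression of a polynomial in $g$. The coefficient of $g$ is $W+[S_1,\sN]=W_0$. That of $g^2$ is $\widetilde W+[S_2,\sN]=\widetilde W_0$. For $3\le i\le5$ the coefficient of $g^i$ lies in $\cP^{2i+1}$ and contributes $O(M^in^{1-i})$. Hence $A'|_\Pi=A^\sharp(g)+O(\eta)$.

\noindent 4. Let $\chi_1,\chi_2\ge0$ be smooth functions of $\sN/n$, with $\chi_1^2+\chi_2^2=1$, $\chi_1=1$ on $[0,2]$ and $\chi_1=0$ on $[3,\infty)$. The matrix $A'-\sN$ has bounded bandwidth in $j$, and its blocks with $j\le4n$ are $O(M)$. So the double commutators are $O(M/n^2)$. Also $A'\ge\sN-CM$, so $\chi_2A'\chi_2\ge(2n-CM)\chi_2^2$. Now apply Lemma \ref{ims} to $A'$ and use \eqref{count}.
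\end{proof}

On the $j$-th shell,
\[
A^\sharp(g)=j+\tfrac12gj^3(X+\varepsilon Z),\qquad X=2j^{-3}W_0,\quad Z=2j^{-5}\widetilde W_0,\quad\varepsilon=gj^2=O(M/n).
\]
The matrices $X,Z$ have bounded norm and bounded bandwidth in $a$. Let $w_{j,k}(\varepsilon)$ be the $k$-th eigenvalue of $X+\varepsilon Z$ of the given parity. Define the \textbf{model levels} $\nu_{j,k}$ by the equation
\begin{equation}\label{model}
\nu=j+\tfrac12g(\nu)j^3\,w_{j,k}\big(g(\nu)j^2\big).
\end{equation}
Its right side is $j+O(M)$ and has Lipschitz constant $O(M/n)$ in $\nu$. So it has at most one solution in $[n/2,3n/2]$. By Proposition \ref{normal}, the $\nu_i$ in $|\nu-n|\le n/4$ can be matched one to one with the model levels, with errors $O(\eta)$. Here and below, a matching within an interval may pair a point near an endpoint with one just outside.

\subsection{The eigenvalues in one shell.}
On the cylinder $(\theta,p)\in(\R/2\pi\Z)\times(0,1)$ let
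\[
X_0(\theta,p)=4p(1-p)(3+2\cos\theta),\qquad \cI(w)=\frac1{2\pi}\operatorname{area}\{X_0\le w\}.
\]
Up to an additive constant, $X_0$ is the invariant of \cite{So,He}. The level set $X_0=w$ is one circle for $1<w<5$. For $0<w<1$ it consists of two circles, which avoid $p=1/2$ and are exchanged by $(\theta,p)\mapsto(-\theta,1-p)$. We have $\cI'=\kappa$, see Appendix 1.

We use the regular Bohr--Sommerfeld rule in one degree of freedom \cite{VN1,VN2}, in the following form. Let $P$ be a self-adjoint $h$-pseudodifferential operator on the circle with a compactly supported classical symbol. Let $J\not\ni0$ be a compact interval of regular values of its principal symbol. To each connected family of level curves over $J$ belong smooth functions $\mathcal J_0,\mathcal J_1$, where $\mathcal J_0'$ is the period of the Hamiltonian flow. Up to $O(h^2)$, and with multiplicity, the eigenvalues of $P$ in $J$ are the union over these families of the solutions of
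\begin{equation}\label{BS}
\mathcal J_0(w)+h\mathcal J_1(w)\in2\pi h\Z .
\end{equation}

\begin{lemma}\label{shell}
Let $J$ be a compact subinterval of $(0,1)$ or $(1,5)$. There are smooth real functions $\cI_1,\bar Z$ near $J$ and real numbers $\sigma_j$ with the following property. For $j$ large and $\varepsilon\ge0$ small, $w_{j,k}(\varepsilon)$ and the solution $w$ of
\begin{equation}\label{shellrule}
\frac j2\,\cI\big(w-\varepsilon\bar Z(w)\big)+\cI_1(w)=k+\sigma_j
\end{equation}
differ by $O(j^{-2}+\varepsilon^2)$ whenever one of them lies in $J$.
\end{lemma}

\begin{proof}
We work on an interval slightly larger than $J$ and put $h=1/j$.

\noindent 1. Let $0<\delta<\frac12\min J$. Take $\chi\in C_c^\infty((0,1);[0,1])$, symmetric about $1/2$, such that $\{\chi>0\}$ is an interval and $\chi=1$ where $20p(1-p)\ge\delta/4$. Put $X_\chi=\chi(h\sN_1)X\chi(h\sN_1)$, and define $Z_\chi$ likewise.

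By \eqref{W0}, the row of $X+\varepsilon Z$ with $h\sN_1=p$ has absolute sum at most $20p(1-p)+O(h+\varepsilon)$. The same holds for $X_\chi+\varepsilon Z_\chi$, and the two matrices have the same compression to $\{20p(1-p)\ge\delta/4\}$. Apply Lemma \ref{ims} to their negatives, with symmetric cutoffs in $h\sN_1$ and with $\chi_2$ supported in $\{20p(1-p)\le\delta/2\}$. It shows that in each parity their eigenvalues above $\delta$, counted from the top, agree up to $O(h^2)$. So we may replace $X,Z$ by $X_\chi,Z_\chi$.

Identify $\phi_a\otimes\phi_b$ with $e^{ia\theta}$. Then $X_\chi$ and $Z_\chi$ are finite sums of terms $e^{id\theta}c(hD_\theta,h)$, with $c$ smooth and compactly supported in $0<p<1$. They are therefore classical pseudodifferential operators on the circle. (Equivalently, they are Berezin--Toeplitz operators on the two-torus.) The principal symbol of $X_\chi$ is $\chi^2X_0$, which has the same level sets as $X_0$ above $\delta$.

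\noindent 2. Let $\varepsilon=0$. If $J\subset(1,5)$, there is one family of curves, with period $2\pi\cI'$. On $\{\chi>0\}$, $X_\chi$ is a Jacobi matrix with positive off-diagonal entries that commutes with the reflection. Its eigenvalues are thus simple and alternate in parity. Taking every second solution of \eqref{BS} gives \eqref{shellrule}.

If $J\subset(0,1)$, there are two families, each with period $\pi\cI'$. A normalized eigenvector $v$ is microlocalized on its level set, so it is $O(h^\infty)$ near $p=1/2$. Hence $\operatorname{sgn}(h\sN_1-\frac12)v$ is an $O(h^\infty)$ quasimode of the opposite parity. By \eqref{BS}, an interval of length $ch$ contains at most one eigenvalue from each family. So the eigenvalues form pairs of width $O(h^\infty)$, each with one member from each family and one of each parity. Either family now gives \eqref{shellrule}.

\noindent 3. Let $Z_0$ be the principal symbol of $Z_\chi$, and let $\bar Z(w)$ be its time average over a component of $X_0=w$. By symmetry, $\bar Z$ does not depend on the component. In action-angle variables we find a real $y\in C_c^\infty$ with $Z_0-\bar Z(X_0)=\{X_0,y\}$ near $X_0^{-1}(J)$. Dividing $Z_0-\bar Z(w)-\{\chi^2X_0,y\}$ by $\chi^2X_0-w$ and quantizing, we obtain
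\[
Z_\chi-\bar Z(w)=\frac ih[X_\chi,\operatorname{Op}(y)]+O(1)(X_\chi-w)+O(h),
\]
uniformly for $w$ near $J$.

Let $v$ be a normalized eigenvector of $X_\chi+\varepsilon Z_\chi$ with eigenvalue $w$. Then $(X_\chi-w)v=O(\varepsilon)$, and
\[
\langle v,[X_\chi,\operatorname{Op}(y)]v\rangle=-\varepsilon\langle v,[Z_\chi,\operatorname{Op}(y)]v\rangle=O(\varepsilon h).
\]
Thus $\langle v,Z_\chi v\rangle=\bar Z(w)+O(h+\varepsilon)$. The ordered eigenvalues $w(\varepsilon)$ are Lipschitz and piecewise analytic, with derivative $\langle v,Z_\chi v\rangle$. Integration gives
\[
w(\varepsilon)-\varepsilon\bar Z(w(\varepsilon))=w(0)+O(\varepsilon h+\varepsilon^2).
\]
We insert this in the rule of step 2. Replacing $\cI_1(w(0))$ by $\cI_1(w(\varepsilon))$ moves the solution by $O(\varepsilon h)$, and the lemma follows.
\end{proof}

\section{A limit theorem for superposed ladders of levels.}\label{s4}

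Let $\Omega\subset\R^2$ be open and let $\varphi_0(t,x)$ be smooth and real on $\Omega$, with $\partial_t\varphi_0>0$. A functional of \emph{size} $d$ is one of the form
\[
\mathcal Lf=\sum_\alpha\sum_{b<d_\alpha}c_{\alpha b}f^{(b)}(x_\alpha),\qquad\sum_\alpha d_\alpha=d .
\]
We call $\varphi_0$ \textbf{nondegenerate of order $r$} if, for every $t$ and every $d\le r$, no nonzero functional of size $d$ with nodes $(t,x_\alpha)\in\Omega$ annihilates all of $\partial_t\varphi_0(t,\cdot),\dots,\partial_t^d\varphi_0(t,\cdot)$. For $r=2$ this holds if the sections of $\Omega$ at fixed $t$ are intervals and
\begin{equation}\label{twist}
\partial_x\big(\partial_t^2\varphi_0/\partial_t\varphi_0\big)\ne0 .
\end{equation}

We consider a sequence of data: numbers $M>0$ and $T\to\infty$, a translate $\mathcal X$ of $M^{-1}\Z$, and real functions $\varphi\to\varphi_0$ in $C^\infty$ on compact subsets of $\Omega$. The \textbf{ladder points} are the $(\tau,x)$ with
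\[
x\in\mathcal X,\qquad T\varphi(\tau,x)\in\Z+\sigma .
\]
The offset $\sigma$ may depend arbitrarily on the data, on $x$, and on the component of $\Omega$. All estimates are meant far enough along the sequence.

\begin{lemma}\label{osc}
Let $\varphi_0$ be nondegenerate of order $d$ and let $K\subset\Omega$ be compact. Let $x_1,\dots,x_d$ be distinct, and let $\alpha\in C^1(\R)$ be supported where all $(t,x_q)\in K$. If $l\in\Z^d$ and $l_i\ne0$, then
\[
\Big|\int\alpha(t)\,\e\Big(T\sum_ql_q\varphi(t,x_q)\Big)dt\Big|\le C\|\alpha\|_{C^1}\Big(T|l_i|\prod_{q\ne i}|x_i-x_q|\Big)^{-1/d},
\]
with $C$ independent of the data, of $l$ and of the $x_q$.
\end{lemma}

\begin{proof}
1. By Newton's interpolation formula there is $\gamma\in\R^d$ such that
\[
\sum_ql_qf(x_q)=\sum_q\gamma_q\,f[x_1,\dots,x_q]
\]
for all $f$, where the brackets denote divided differences. The polynomial $f(x)=\prod_{q\ne i}(x-x_q)$ has bounded divided differences. Hence $|\gamma|\ge c|l_i|\prod_{q\ne i}|x_i-x_q|$.

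\noindent 2. Extend $\varphi$ and $\varphi_0$ to $\R^2$ with a fixed cutoff equal to one near $K$. Their divided differences in $x$ are then smooth in $t$ and in the nodes, and those of $\varphi$ converge in $C^\infty$ to those of $\varphi_0$. Even when nodes coincide, a nontrivial combination of the $d$ divided differences is a nonzero functional of size $d$. So the matrix
\[
\big(\partial_t^p\varphi_0(t,\cdot)[x_1,\dots,x_q]\big)_{1\le p,q\le d}
\]
is invertible on the whole compact set where all $(t,x_q)\in K$.

It follows that $F(t)=|\gamma|^{-1}\sum_ql_q\varphi(t,x_q)$ is bounded in $C^{d+1}$ and satisfies $\max_{1\le p\le d}|F^{(p)}|\ge c$ on the support of $\alpha$. We cover this support by boundedly many intervals, on each of which one of these derivatives has modulus at least $c/2$. On each we apply van der Corput's lemma \cite[Ch.~VIII, \S1.2]{St}, or integrate by parts if $p=1$. The resulting bound is $C\|\alpha\|_{C^1}(T|\gamma|)^{-1/d}$.
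\end{proof}

For compact $K\subset\Omega$ put $D_K(t)=\int\mathbf 1_K(t,x)\,\partial_t\varphi_0(t,x)\,dx$. A starred sum runs over tuples of distinct ladder points in $K$.

\begin{proposition}\label{ladder}
Let $r\ge2$ and let $\varphi_0$ be nondegenerate of order $r$. Suppose that $M\to\infty$ and $M^{r^2-1}=o(T)$. Let $K\subset\Omega$ be compact with boundary of measure zero. Then, for $1\le d\le r$ and $F\in C_c(\R^{1+d})$,
\begin{equation}\label{corr}
\int\sum\nolimits^*F\big(t,TM(\tau_1-t),\dots,TM(\tau_d-t)\big)\,dt\longrightarrow\int F(t,y)\,D_K(t)^d\,dt\,dy .
\end{equation}
This remains true if the $\tau$'s are moved by amounts that are uniformly $o(1/TM)$.
\end{proposition}

\begin{proof}
1. The assertion is vague convergence of positive measures, so it suffices to take $F=b(t)\prod f_q(y_q)$ with nonnegative factors in $C_c^\infty$. Approximating $\mathbf 1_K$ from above and below, we may replace the restriction to $K$ by a weight $a\in C_c^\infty(\Omega)$. Two ladder points with the same $x$ are at least $c/T$ apart. Since $M\to\infty$, only tuples with distinct $x_q$ contribute.

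\noindent 2. Fix $x$. Poisson summation in the variable $T\varphi(\tau,x)-\sigma$ gives
\[
\sum_\tau a(\tau,x)f_q\big(TM(\tau-t)\big)=\frac1M\sum_{l\in\Z}\e\big(l(T\varphi(t,x)-\sigma)\big)\,\alpha_q(t,x,l/M),
\]
where
\[
\alpha_q(t,x,\beta)=\int f_q(y)\,(a\,\partial_t\varphi)\Big(t+\frac y{TM},x\Big)\,\e\Big(\beta\int_0^y\partial_t\varphi\Big(t+\frac{y'}{TM},x\Big)dy'\Big)dy .
\]
The inner integral has bounded derivatives, and its $y$-derivative is at least $c$. Integration by parts yields $|\alpha_q|+|\partial_t\alpha_q|\le C(1+|\beta|)^{-2}$.

\noindent 3. Multiply these expansions for $q=1,\dots,d$, integrate against $b$, and sum over distinct $x_1,\dots,x_d$. The terms with $l=0\in\Z^d$ form a Riemann sum for the right side of \eqref{corr}, with $a$ in place of $\mathbf 1_K$. To each other term we apply Lemma \ref{osc}, with an index $i$ such that $l_i\ne0$. For $d\ge2$,
\[
M^{-d}\sum_{x_1,\dots,x_d}\prod_{q\ne i}|x_i-x_q|^{-1/d}\le C,\qquad
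\sum_{l:\,l_i\ne0}|l_i|^{-1/d}\prod_q\Big(1+\frac{|l_q|}M\Big)^{-2}\le CM^{d-1/d}.
\]
So these terms total $O\big((M^{d^2-1}/T)^{1/d}\big)=o(1)$. For $d=1$ they total $O(M/T)$. The last assertion follows from the uniform continuity of $F$.
\end{proof}

In the cases $d=1,2$, integrating out $y_1$ gives
\begin{equation}\label{onetwo}
\begin{split}
\frac1{TM}\sum\nolimits^*F(\tau_1)&\longrightarrow\int F(t)D_K(t)\,dt,\\
\frac1{TM}\sum\nolimits^*F\big(\tau_1,TM(\tau_2-\tau_1)\big)&\longrightarrow\int F(t,y)D_K(t)^2\,dt\,dy .
\end{split}
\end{equation}
The limits are absolutely continuous. Hence \eqref{corr} and \eqref{onetwo} extend to indicator functions of bounded sets with boundary of measure zero.

\section{Proof of Theorems \ref{thm1} and \ref{thm3}.}\label{s5}

\subsection{Reduction to ladders.}\label{s51}
Condition \eqref{standing} on $M$ holds in all the cases considered. Put
\[
\nu=n+Mt,\qquad j=n+Mx,\qquad T=n/2 .
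\]
Equation \eqref{model} becomes $w_{j,k}(\varepsilon)=w$, where
\[
w=(t-x)\frac{n^7}{\nu^4j^3},\qquad\varepsilon=\frac{2M\nu^4j^2}{n^7}.
\]
As functions of $(t,x)$, these tend to $t-x$ and $0$ in $C^\infty$ on compact sets.

Let $J_\delta=[\delta,1-\delta]\cup[1+\delta,5-\delta]$. Apply Lemma \ref{shell} to the two intervals of $J_{\delta/2}$, and let $\Omega$ be the set where $t-x$ lies in their interior. On compact subsets of $\Omega$,
\[
\varphi(t,x)=\frac jn\,\cI\big(w-\varepsilon\bar Z(w)\big)+\frac2n\,\cI_1(w)\longrightarrow\varphi_0(t,x)=\cI(t-x).
\]
By Lemma \ref{cheb} in Appendix 1, $\varphi_0$ is nondegenerate of every order. Let
\[
K=\{(t,x):-1\le t\le3,\ t-x\in J_\delta\},\qquad D_\delta=\int_{J_\delta}\kappa .
\]
Then $D_K=D_\delta$ on $[-1,3]$, and $D_\delta\to1$ as $\delta\to0$.

By Proposition \ref{normal} and Lemma \ref{shell}, the ladder points in $K$ correspond to distinct levels $\nu_i$, with errors $O(M^2/n^2)=o(1/TM)$ in the variable $t$. We call these levels \emph{regular}. The other levels with $-1/2\le t\le5/2$ come from $O(M)$ shells and have $w_{j,k}(0)\notin J_{2\delta}$. By Lemma \ref{shell}, $\frac j2D_{2\delta}+O(1)$ of the $\frac j2+O(1)$ numbers $w_{j,k}(0)$ in a shell do lie in $J_{2\delta}$. So the number of irregular levels in this range is at most
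\begin{equation}\label{irr}
C\big(1-D_{2\delta}+o(1)\big)\,TM .
\end{equation}

Finally, if $\lambda=\nu^2/4$ and $\nu_i=n+M\tau$ with $t,\tau$ bounded, then $\lambda_i-\lambda=(1+o(1))TM(\tau-t)$ and $d\lambda=(1+o(1))TM\,dt$.

\subsection{Conclusion of the proofs.}

\begin{proof}[Proof of Theorem \ref{thm1}]
1. Divide $[n,n+\ell]$ into intervals with lengths between $M$ and $2M$. At the left endpoint $n'$ of any of them, $B^2n'^7/16$ lies in $[M,2^7M]$. It suffices to prove convergence along an arbitrary sequence of these intervals, since the convergence is then uniform and can be averaged. Renaming $n'$ as $n$ and passing to a subsequence, we may assume that $\ell/M\to b\in(0,2]$.

\noindent 2. We have $M^{r^2-1}=o(T)$ for every $r$. By Proposition \ref{ladder}, the $d$-th factorial moment measure of the regular part of $\Xi_n$ converges to $D_\delta^d\,dy$ for every $d$. By the method of moments, this part converges to the Poisson process of intensity $D_\delta$. By \eqref{irr}, the probability that a given bounded interval contains an irregular point of $\Xi_n$ is $O(1-D_{2\delta})+o(1)$. Letting $\delta\to0$ proves the first assertion. In the same way, \eqref{onetwo} and \eqref{irr} give $\#\{i:\lambda_i\in\Lambda\}\sim|\Lambda|$.

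\noindent 3. Return to the original $\Lambda$. The levels cut it into intervals of lengths $\gamma$, and
\[
\PP\big(\Xi_n([0,s])=0\big)=|\Lambda|^{-1}\sum_\gamma(\gamma-s)_++O(s/|\Lambda|).
\]
The first term on the right is convex in $s$ and converges to $e^{-s}$, so its one-sided derivatives converge to $-e^{-s}$. Thus $|\Lambda|^{-1}\#\{\gamma>s\}\to e^{-s}$, which is \eqref{gaps}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
1. For part (2) we repeat steps 1 and 2 above. The first $r$ factorial moments of the number of regular points in $[0,s]$ converge to the powers of $D_\delta s$. By the Bonferroni inequalities, the probability that there is no such point lies asymptotically between the Taylor polynomials of $e^{-D_\delta s}$ of degrees $r-1$ and $r$. So does $e^{-D_\delta s}$, and the two polynomials differ by at most $s^r/r!$. Now let $\delta\to0$.

\noindent 2. For part (1), $t$ ranges over $[0,1/M]$ and $\mathcal X=M^{-1}\Z$. We enlarge the range of $t$ in $K$ accordingly. Only boundedly many ladders occur. Consider an interval of $t$ on which the set of $x\in\mathcal X$ with $t-x\in J_\delta$ does not change. By Lemma \ref{osc} and Weyl's criterion, $t$ and the phases $T\varphi(t,x)-\sigma$ modulo one become independent and uniformly distributed there.

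The ladder $x$ has no point in $[t,t+s/TM]$ exactly when its phase avoids an arc of length $\min(1,s\kappa(t-x)/M_0)+o(1)$. We multiply these probabilities, average over $y=Mt$, and let $\delta\to0$ using \eqref{irr}. This gives \eqref{cross}. By \eqref{kappas} below, $\kappa\ge c$ on $(0,5)$, so the right side of \eqref{cross} equals $(1-5M_0)_+$ for large $s$.
\end{proof}

\section{Spectral analysis near the ionization threshold.}\label{s6}

From now on $B>0$ is fixed, constants may depend on it, and we drop the notation of sections \ref{s2}, \ref{s3} and \ref{s5}. We write $E_i=B/2-1/(2\nu_i^2)$, so that $\mu_i=B\nu_i^5$. The levels $\nu_i$ belonging to $\cH_m$ are denoted by $\nu_{m,0}\le\nu_{m,1}\le\cdots$. A typical level of size $\nu$ has $m\asymp\nu^4$ and $k\asymp\nu$, and we must locate it to within $o(\nu^{-4})$.

\subsection{Reduction to the lowest Landau level.}
For $m\ge0$ put $R=(2(m+1)/B)^{1/2}$ and $r_0=(z^2+R^2)^{1/2}$. On $L^2(\R)$ let
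\[
P_\pm=-\frac12\frac{d^2}{dz^2}-\frac1{r_0}-\frac{3R^2}{4Br_0^5}\mp\frac{C_0R^2}{r_0^6}.
\]

\begin{lemma}\label{landau}
There are $m_0$ and $C_0$ such that, for $m\ge m_0$ and all $k\ge0$, the number $-1/(2\nu_{m,k}^2)$ lies between the $k$-th eigenvalues of $P_+$ and $P_-$. There are no levels with $m\le-m_0$. For each fixed $m$, the number of levels below $\nu$ is $O(\nu)$.
\end{lemma}

\begin{proof}
1. On $\cH_m$ we have $H(B)-B/2=-\frac12\partial_z^2+H_\perp-V$, where $V=1/|\x|$ and
\[
H_\perp=-\frac1{2\rho}\partial_\rho\rho\partial_\rho+\frac12\Big(\frac m\rho-\frac{B\rho}2\Big)^2-\frac B2 .
\]
For $m\ge0$ the spectrum of $H_\perp$ is $\{0,B,2B,\dots\}$, with ground state $\rho^me^{-B\rho^2/4}$. Let $\Pi$ project onto this state. Let $\bar V(z)$ and $\mathcal V(z)$ be the mean and variance of $V$ in it.

For large $m$ we have $\rho^{-1}\le\frac B8+\frac18(m/\rho-B\rho/2)^2$, as one sees by separating $\rho\ge8/B$ from $\rho\le8/B$. Hence $V\le\frac14(H_\perp+B)$, and the compression of $H_\perp-V$ to the range of $1-\Pi$ is at least $B/2$. At fixed $z$ the cross term satisfies
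\[
2|\langle(1-\Pi)\psi,V\Pi\psi\rangle|\le\tfrac B2\|(1-\Pi)\psi\|^2+\tfrac2B\mathcal V\|\Pi\psi\|^2 .
\]
Thus $H_\perp-V\ge-(\bar V+2\mathcal V/B)\Pi$. By min-max, the $k$-th eigenvalue lies between those of $-\frac12\partial_z^2-\bar V-2\mathcal V/B$ and $-\frac12\partial_z^2-\bar V$.

\noindent 2. In the ground state, $B\rho^2/2$ has the Gamma distribution with parameter $m+1$. So $\rho^2-R^2$ has mean zero, variance $2R^2/B$, and $L^p$ norm $O(R)$ for each fixed $p$. Also $R/\rho$ has bounded $L^p$ norm for large $m$. We expand $V$ in $\rho^2$ about $R^2$. The remainder after $d$ terms is at most $C|\rho^2-R^2|^d\,r_0^{-2d-1}(1+R/\rho)^{2d+1}$. The cases $d=3$ and $d=1$ give
\[
\bar V=\frac1{r_0}+\frac{3R^2}{4Br_0^5}+O(R^2r_0^{-6}),\qquad\mathcal V=O(R^2r_0^{-6}).
\]
This proves the first assertion.

\noindent 3. For $m\ge m_0$, step 1 gives $H(B)-B/2\ge-B/4$ on $\cH_m$. Passing to $\cH_{-m}$ adds $Bm$, so that sector has no levels. For fixed $m$, impose Neumann conditions at $z=\pm1$. The operator in the slab has compact resolvent. Outside the slab we use $V\le1/|z|$ and separate variables. Finitely many eigenvalues of $H_\perp\ge0$ contribute, each through a one-dimensional Coulomb problem with $O(\nu)$ eigenvalues below $-1/(2\nu^2)$.
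\end{proof}

\subsection{A uniform quantization rule.}
Put
\begin{equation}\label{hs}
h=R^{-1/2},\qquad s=\frac R{2\nu^2},\qquad\text{so that}\qquad m+1=2B\nu^4s^2,\qquad\frac1h=\nu\sqrt{2s}.
\end{equation}
With $u(\zeta)=(1+\zeta^2)^{-1/2}$, define the action
\begin{equation}\label{Y}
Y(s)=\frac2\pi\int_\R\sqrt{s\,(u(\zeta)-s)_+}\;d\zeta,\qquad0<s\le1 .
\end{equation}
By Lemma \ref{action} in Appendix 2, $Y$ continues analytically past $s=1$, satisfies $Y'<0$, and decreases from $2$ to $0$ on $(0,1]$. The next rule is uniform from the bottom of the well, $s=1$, to the threshold, $s=0$.

\begin{proposition}\label{rule}
There is a smooth real function $\mathcal E(h,s)$ on $0<h<c$, $0<s<1+c$, satisfying $|(h\partial_h)^a(s\partial_s)^b\mathcal E|\le C_{ab}h$, with the following property. For large $m$ and all $k\ge0$, the equation
\begin{equation}\label{quant}
\nu Y(s)-\tfrac12+\mathcal E(h,s)=k
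\end{equation}
has a unique solution $\nu=\tilde\nu_{m,k}$, and $\nu_{m,k}=\tilde\nu_{m,k}+O(m^{-5/4})$ uniformly in $k$.
\end{proposition}

\begin{proof}
1. Let $\psi$ be the real $k$-th eigenfunction of $P_\pm$, with eigenvalue $-1/(2\nu^2)$. In the variable $\zeta=z/R$,
\[
h^2\psi''=q\psi,\qquad q=q_0-\frac3{2B}h^4u^5\mp2C_0h^6u^6,\qquad q_0=2(s-u),
\]
and $0<s\le1+O(h^4)$. The function $\psi$ is even or odd. It has $k$ real zeros, all in the interval where $q<0$.

Put $\zeta=\sinh\omega$, so that $u=1/\cosh\omega$. The strip $|\im\omega|<\pi/4$ is mapped onto the region $(\im\zeta)^2-(\re\zeta)^2<1/2$. There $|u|\le\sqrt2$ and $\psi$ is holomorphic. By Gronwall's inequality on vertical segments, $\psi$ and $\psi'$ tend to zero along horizontal lines.

In the open first quadrant $\im u<0$. Since $q$ is a real polynomial in $u$ with derivative $-2+O(h^4)$, we have $\im q>0$ there. So, for $\re\zeta\ge0$ and $\im\zeta>0$ in the region,
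\[
\im\big(\bar\psi\psi'\big)(\zeta)=-h^{-2}\int_0^\infty\big(|\psi|^2\im q\big)(\zeta+y)\,dy<0 .
\]
By parity and reality, $\psi$ has no nonreal zeros in the region, and the imaginary part of $f=h\psi'/\psi$ has the sign opposite to that of $\im\zeta$.

\noindent 2. Let $\Gamma$ be the positively oriented rectangle in the $\omega$-plane with vertices $\pm A\pm i\pi/8$, where $A=\log(20/s)$. It encloses the real zeros of $\psi$ and the two zeros of $q_0=2u(s\cosh\omega-1)$, counted with multiplicity. In a neighborhood of $\Gamma$ of fixed small width, $|s\cosh\omega-1|\asymp1$, so $|q_0|\asymp|u|$ uniformly for $0<s<1+c$. Let $f_0$ be the branch of $\sqrt{q_0}$ in this neighborhood that is negative at $A$. The argument principle gives
\begin{equation}\label{dunham}
k=\frac1{2\pi ih}\oint_\Gamma f\,\frac{d\omega}u .
\end{equation}

On the real axis, $f<0$ near $A$ and $f>0$ near $-A$. Together with step 1, this shows that $f$ omits a closed half-line from the origin on every disk of fixed small radius near $\Gamma$. On such a disk $\log f$ has bounded imaginary part, so $|\partial_\omega f|\le C|f|$ at its center.

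Put $\hbar=h|u|^{1/2}$. The Riccati equation
\[
f^2=q-hu\,\partial_\omega f
\]
now gives $|f|\le C|u|^{1/2}$, and then $f^2=q_0(1+O(\hbar))$. The sign at $A$ shows that $f=f_0(1+O(\hbar))$.

\noindent 3. Define, independently of the sign $\pm$ and of $k$,
\[
f_{i+1}=f_0\Big(1-\frac{\frac3{2B}h^4u^5+hu\,\partial_\omega f_i}{q_0}\Big)^{1/2}.
\]
The function $f$ satisfies the same relation, with $f$ in place of $f_i$ and $f_{i+1}$ and an extra term $O(\hbar^6)$ inside the root. Cauchy's estimates on successively thinner neighborhoods give $|f-f_i|\le C|u|^{1/2}\hbar^{i+1}$ for $i\le5$. Since $\oint_\Gamma|u|^{1/2}|d\omega|\le C$ uniformly in $s$, \eqref{dunham} becomes
\begin{equation}\label{Phi}
k=\Phi(h,s)+O(h^5),\qquad\Phi(h,s)=\frac1{2\pi ih}\oint_\Gamma f_5\,\frac{d\omega}u .
\end{equation}

\noindent 4. The function $\Phi$ is defined and real for all small $h$ and $0<s<1+c$. The recursion gives
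\[
f_5=f_0-\tfrac14hu\,\partial_\omega\log q_0+O(|u|^{1/2}\hbar^2).
\]
For $s<1$ we collapse the contour onto the interval between the turning points and find that $f_0$ contributes $Y(s)/(h\sqrt{2s})=\nu Y(s)$. By analytic continuation this also holds for $s\ge1$. The second term contributes $-1/2$. The remaining contribution, which we call $\mathcal E$, is $O(h)$. This bound persists, with the same contour, when $h$ and $s$ move in complex disks of radii $ch$ and $cs$. Cauchy's estimates then bound the derivatives of $\mathcal E$ as claimed.

At fixed $m$ we have $\partial_\nu\Phi=Y-2sY'+O(h/\nu)\ge c$. Also $\Phi$ is negative near $s=1+c$ and tends to infinity with $\nu$. So \eqref{quant} has a unique solution. By \eqref{Phi}, the values of $\nu$ for both $P_+$ and $P_-$ lie within $O(h^5)=O(m^{-5/4})$ of it. Lemma \ref{landau} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm2}.}\label{s7}

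We study the levels in $[2n/3,5n/2]$ as $n\to\infty$. The ladders are labeled by $k$, and $m$ varies along each ladder. Define $G$ by $G(Y(s))=s^2$, and put $G_1(y)=4G(y)-yG'(y)$.

\subsection{Large angular momenta.}\label{s71}
Put
\[
\nu=nt,\qquad k=nx,\qquad m+1=T\varphi,\qquad T=2Bn^4,\qquad M=n .
\]
By \eqref{hs}, equation \eqref{quant} reads $x=tY(\varphi^{1/2}/t^2)+o(1)$, where the error tends to zero in $C^\infty$ on compact sets of $(t,\varphi)$. Since $Y'<0$, it can be solved for $\varphi$, and
\[
\varphi(t,x)\longrightarrow\varphi_0(t,x)=t^4G(x/t)\qquad\text{on }\Omega=\{t>0,\ -c<x/t<2\}.
\]
With $y=x/t$ we have $\partial_t\varphi_0=t^3G_1(y)$ and
\[
\partial_t^2\varphi_0/\partial_t\varphi_0=\big(3-yG_1'(y)/G_1(y)\big)/t .
\]
By Lemma \ref{action}, if $c$ is small then $\partial_t\varphi_0>0$ and \eqref{twist} holds. Since $M^3=o(T)$, Proposition \ref{ladder} applies with $r=2$. We take
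\[
K=\{1/2\le t\le3,\ 0\le x\le tY(\delta^2)\}.
\]
The ladder points in $K$ are exactly the points $(\tilde\nu_{m,k}/n,k/n)$ in $K$. They have $m\asymp n^4$, so the true levels differ from them by $O(n^{-6})=o(1/TM)$ in the variable $t$. Hence \eqref{onetwo} holds for the corresponding set $\cA$ of true levels. By Lemma \ref{action}, as $\delta\to0$,
\begin{equation}\label{dens}
D_K(t)=t^4\int_0^{Y(\delta^2)}G_1\ \nearrow\ 5t^4\int_0^2G=\tfrac52t^4 .
\end{equation}

\subsection{Small angular momenta.}
Let $\cA'$ be the set of the remaining levels in $[2n/3,5n/2]$. By \eqref{quant}, they have $m\le C\delta^4n^4$. For a set $\mathcal B$ of levels define
\[
\|\mathcal B\|^2=\sum_{p\in\Z}\#\big\{\nu_i\in\mathcal B:p\le n^4\nu_i<p+1\big\}^2 .
\]
The quantity $\|\mathcal B\|$ is subadditive. By the Cauchy--Schwarz inequality, the number of pairs in $\mathcal B\times\mathcal B'$ at distance $O(n^{-4})$ is $O(\|\mathcal B\|\|\mathcal B'\|)$. By section \ref{s71}, $\|\cA\|^2\le Cn^5$ for large $n$, with $C$ independent of $\delta$.

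\begin{lemma}\label{edge}
For small $\delta$ and large $n$, $\|\cA'\|\le C\delta^2n^{5/2}$, with $C$ independent of $\delta$.
\end{lemma}

\begin{proof}
1. Consider the levels with $2BL^4\le m+1\le32BL^4$ and $n'\le\nu\le n'+L$. We claim that, if $L$ and $n'/L$ exceed a constant, they form at most $CL^5$ pairs at distance at most $L^{-4}$, diagonal pairs included. It suffices to prove a bound $O(L^5)$ along every sequence with $L\to\infty$ and $n'/L\to\infty$. Put
\[
\nu=n'+Lt,\qquad k=2n'+Lx,\qquad m+1=T\varphi,\qquad T=2BL^4,\qquad M=L .
\]
Then $\sqrt s=L\varphi^{1/4}/\nu\to0$. By Lemma \ref{action}, $Y(s)=2-\sqrt s\,\Upsilon(s)$, with $\Upsilon$ analytic and positive at $0$. So \eqref{quant} reads $x=2t-\Upsilon(0)\varphi^{1/4}+o(1)$ in $C^\infty$ on compact sets, and
\[
\varphi\longrightarrow\big((2t-x)/\Upsilon(0)\big)^4\qquad\text{on }\{x<2t\}.
\]
This limit satisfies \eqref{twist}. The levels in question lie over a fixed compact subset of $\{x<2t\}$, and the error in $t$ is $O(L^{-6})=o(1/TM)$. By \eqref{onetwo}, the number of pairs is $O(TM)=O(L^5)$.

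\noindent 2. Let $\cA'_L$ be the part of $\cA'$ in the above range of $m$, where $L$ is dyadic and $L_0\le L\le C\delta n$. We cover $[2n/3,5n/2]$ by $O(n/L)$ overlapping intervals of length $L$. Since $n^{-4}\le L^{-4}$, step 1 gives $\|\cA_L'\|^2\le CnL^4$. By Lemma \ref{landau}, only $O(n)$ levels have $m+1\le2BL_0^4$. Therefore
\[
\|\cA'\|\le C\sqrt n\sum_LL^2+O(n)\le C\delta^2n^{5/2}.\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof.}
By Lemma \ref{edge}, $\cA'$ has $O(\delta^4n^5)$ elements, and they take part in $O(\delta^2n^5)$ pairs at distance $O(n^{-4})$. Letting $\delta\to0$ and using \eqref{dens}, we see that \eqref{onetwo} holds for the set of all levels, over $2/3<t<5/2$, with $\frac52t^4$ in place of $D_K(t)$.

The first relation in \eqref{onetwo} shows that the number of $\nu_i\in(n,2n]$ is asymptotic to
\[
2Bn^5\int_1^2\tfrac52t^4\,dt=B(2n)^5-Bn^5 .
\]
If $t=\nu_i/n$ and $y=2Bn^4(\nu_j-\nu_i)$ is bounded, then $\mu_j-\mu_i=\frac52t^4y+o(1)$. The second relation therefore shows that the number of pairs $i\ne j$ with $\nu_i\in(n,2n]$ and $\mu_j-\mu_i\in[a,b]$ is asymptotic to $(b-a)\big(B(2n)^5-Bn^5\big)$. Summing over dyadic intervals proves Theorem \ref{thm2}.\qed

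\section{Appendix 1: The period of the averaged diamagnetic flow.}

For fixed $\theta$ put $c=3+2\cos\theta$. The set of $p$ with $X_0>w$ has length $\sqrt{(1-w/c)_+}$. Hence
\[
\cI(w)=1-\frac1\pi\int_0^\pi\sqrt{(1-w/c)_+}\,d\theta .
\]
Since $|d\theta|=dc/\sqrt{(c-1)(5-c)}$, differentiation gives $\cI'=\kappa$, with $\kappa$ as in \eqref{kappa}.

For $1<w<5$, the quartic in \eqref{kappa} is positive on $(0,1)$ and on $(w,5)$. Cauchy's theorem in the upper half-plane shows that the integrals over these two intervals are equal. Thus
\begin{equation}\label{kappas}
\kappa(w)=\frac1{2\pi}\int_{I}\frac{dc}{\sqrt{|c(c-1)(5-c)|}\,\sqrt{|c-w|}},\qquad
I=\begin{cases}(1,5),&0<w<1,\\(0,1),&1<w<5.\end{cases}
\end{equation}

\begin{lemma}\label{cheb}
No nonzero functional of size $d$ with nodes in $(0,1)\cup(1,5)$ annihilates all of $\kappa,\kappa',\dots,\kappa^{(d-1)}$.
\end{lemma}

\begin{proof}
1. In \eqref{kappas} we have $|c-w|=|c-1|+|w-1|$. Inserting $y^{-1/2}=\int_0^\infty e^{-y\beta}(\pi\beta)^{-1/2}d\beta$, we obtain
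\[
\kappa(w)=\int_0^\infty e^{\beta(w-1)}\psi(\beta)\,d\beta\quad(w<1),\qquad
\kappa(w)=\int_{-\infty}^0e^{\beta(w-1)}\psi(\beta)\,d\beta\quad(w>1),
\]
with $0<\psi(\beta)\le C|\beta|^{-1/2}$.

\noindent 2. We may take the functional real. Write it as $\mathcal L=\mathcal L_1+\mathcal L_2$, where $\mathcal L_1$ has nodes in $(0,1)$, $\mathcal L_2$ has nodes in $(1,5)$, and the sizes satisfy $d_1+d_2=d$. Let $F(\beta)=\mathcal L_1e^{\beta(w-1)}$ for $\beta>0$ and $F(\beta)=\mathcal L_2e^{\beta(w-1)}$ for $\beta<0$. Then
\[
\mathcal L\kappa^{(p)}=\int_\R\beta^pF(\beta)\psi(\beta)\,d\beta .
\]
If $\mathcal L_i\ne0$, the exponential polynomial $\mathcal L_ie^{\beta(w-1)}$ has at most $d_i-1$ real zeros, by Rolle's theorem. Counting a possible sign change at the origin, $F$ changes sign at most $d-1$ times. So there is a polynomial $Q$ of degree at most $d-1$ such that $QF\ge0$ and $\int QF\psi>0$. The $d$ moments above cannot all vanish.
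\end{proof}

\section{Appendix 2: The action of the motion along the field.}

\begin{lemma}\label{action}
The function \eqref{Y} has the following properties.
\begin{enumerate}
\item $Y(s)=2-\sqrt s\,\Upsilon(s)$, with $\Upsilon$ analytic near $[0,1]$ and $\Upsilon(0)>0$. Also $Y(1)=0$ and $Y'<0$ on $(0,1]$.
\item $\int_0^2G(y)\,dy=1/2$.
\item On $[0,2)$ we have $G_1>0$ and $(yG_1'/G_1)'\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. With $z=s\zeta$ and $\varrho=(z^2+s^2)^{1/2}$, we have $Y=\frac2\pi\int_\R\sqrt{(\varrho^{-1}-1)_+}\,dz$. So $Y(0)=2$ and $Y(1)=0$. Polar coordinates in the $(s,z)$-plane give
\[
\int_0^2G\,dy=\int_0^12sY\,ds=\frac8\pi\int_0^1\varrho^{3/2}(1-\varrho)^{1/2}d\varrho=\frac12 .
\]
Differentiating in $s$ and changing to the variable $u=s/\varrho$, we find
\[
Y'(s)=-\frac2{\pi\sqrt s}\int_s^1\frac{u\,du}{\sqrt{(u-s)(1-u^2)}}=-\sqrt{\frac2s}\,P(s),
\]
where
\[
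P(s)=\int_0^1\gamma\big(1-(1-s)\beta\big)\frac{d\beta}{\pi\sqrt{\beta(1-\beta)}},\qquad\gamma(u)=u\sqrt{\frac2{1+u}} .
\]
The function $P$ is analytic near $[0,1]$ and positive on it. This proves (1) and (2).

\noindent 2. On $[0,1]$, $\gamma$ is increasing and concave, $u\le\gamma\le1$, and
\[
\gamma'+2u\gamma''=\frac{2-u}{\sqrt2\,(1+u)^{5/2}}>0 .
\]
Hence $P$ is increasing and concave, with $1/2\le P\le1$. It follows that $sP'\le P-P(0)\le P/2$. Since $s\beta\le1-(1-s)\beta$, we also have $P'+2sP''\ge0$.

Put $\sigma=\sqrt s$, $Q(\sigma)=P(\sigma^2)$ and $l=\dot Q/Q$, where the dot denotes $d/d\sigma$. The preceding inequalities give $0\le\sigma\dot Q\le Q$ and $\ddot Q\ge0$. Thus
\begin{equation}\label{lbounds}
0\le l\le1/\sigma,\qquad-\dot l\le l^2 .
\end{equation}

\noindent 3. For $y=Y(\sigma^2)$ we have $\dot y=-2\sqrt2\,Q$. Let $v=y/(2\sqrt2\,Q)\ge0$. Then $y\,d/dy=-v\,d/d\sigma$ and $\dot v=-1-lv$. Since $G=\sigma^4$,
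\[
G_1=4\sigma^3(\sigma+v)>0,\qquad\Theta:=-\frac{yG_1'}{G_1}=\frac{3v}\sigma-\frac{lv^2}{\sigma+v}.
\]
Differentiation gives
\[
\dot\Theta=-\frac{3(1+lv)}\sigma-\frac{3v}{\sigma^2}+\frac{2lv(1+lv)-\dot lv^2}{\sigma+v}-\frac{l^2v^3}{(\sigma+v)^2}.
\]
By \eqref{lbounds}, the third term is at most $lv(2+3v/\sigma)/(\sigma+v)\le3lv/\sigma$. So $\dot\Theta\le-3/\sigma<0$ on $(0,1]$, which proves (3).
\end{proof}

\end{document}
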